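\documentclass[twocolumn,aps,prl]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\nr}[1]{\|#1\|_\rho}

\begin{document}

\title{Absence of Ferromagnetism in a Resonantly Interacting Fermi Gas at All Temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A two-component Fermi gas with zero-range interactions is shown to have no ferromagnetic equilibrium state at any temperature, density or scattering length. We prove that a weak Zeeman field $h$ raises the pressure by at most a constant times $|h|^{17/16}$, with a constant that stays finite as the cutoff is removed. The spin polarization in a bin decreases at least as a power of the bin size, so that large domains are excluded as well. The mixture of atoms and pairs that forms near a broad Feshbach resonance therefore has no Curie temperature.
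\end{abstract}

\maketitle

Strong short-range repulsion between fermions is the classic route to itinerant ferromagnetism. In cold gases, however, a large positive scattering length $a$ comes with a weakly bound pair state. After indirect evidence for a Stoner transition had been reported \cite{Jo}, Sanner \emph{et al.} \cite{Sanner} found that pairs form within about ten Fermi times, in line with theory \cite{Pekker}, and that spin fluctuations remain small. They then asked whether the gas can be ferromagnetic once atoms and pairs have equilibrated. They saw no sign of this at about $0.3\,T_F$, but had to allow for a transition at a lower temperature. Later experiments found signatures of polarized microdomains coexisting with pairs \cite{Amico,Scazza}.

Here we settle the equilibrium question for the homogeneous three-dimensional gas with equal masses. Our first result is a proof that the spontaneous magnetization vanishes throughout the phase diagram, including at any phase transition. Our second result excludes large domains in every state whose free energy is close to the equilibrium value. All interactions among atoms and pairs are included exactly.

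Earlier exact results stop short of this conclusion. Arguments from the Tan relations address saturated ferromagnetism at zero temperature \cite{Barth}. Lieb's singlet theorem \cite{Lieb} concerns the ground state on a finite lattice. Kubo and Kishi \cite{Kubo} bounded the susceptibility of the attractive Hubbard model at all temperatures, but by the inverse bare coupling, which diverges in the zero-range limit. Of the two pressure inequalities of Lee \cite{Lee}, one has the same divergence, and the other permits a magnetization wherever the density jumps. Goto \cite{Goto} recently proved that the zero-range gas is stable, and we adapt that argument for our preliminary estimates. The new step is a construction which replaces the bare coupling in the Kubo--Kishi bound by a two-body $T$ matrix.

We use the standard lattice regularization \cite{Werner}, with spacing $b$, periodic volume $V$ and $\hbar=k_B=2m=1$:
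\begin{equation}
H=\sum_{k\sigma}(\epsilon_k-\mu_\sigma)\psi^\dagger_{k\sigma}\psi_{k\sigma}
-g\int\psi^\dagger_\up\psi^\dagger_\dn\psi_\dn\psi_\up .
\label{H}
\end{equation}
Here $\int=b^3\sum_x$, $\epsilon_k=2b^{-2}\sum_i(1-\cos bk_i)$, and
\[
\frac1g=\int_{\rm BZ}\frac{d^3k}{(2\pi)^3}\frac1{2\epsilon_k}-\frac1{8\pi a}.
\]
Thus $g$ is of order $b$. The zero-range gas, with both of its branches, is the limit $b\to0$. The pressure is $P(\mu_\up,\mu_\dn)=(T/V)\ln{\rm Tr}\,e^{-H/T}$. Let $\Lambda>0$ be any wave number with $T,|\mu|,a^{-2}\le\Lambda^2$.

The first result is the following theorem. \emph{There are universal constants $c,C>0$ such that, for $b\Lambda\le c$, $|h|\le c\Lambda^2$ and all sufficiently large $V$,}
\begin{equation}
0\le P(\mu+h,\mu-h)-P(\mu,\mu)\le C\Lambda^5\left(\frac{|h|}{\Lambda^2}\right)^{17/16}.
\label{main}
\end{equation}
The bound is inherited by every limit $V\to\infty$ followed by $b\to0$. By convexity,
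\[
|n_\up-n_\dn|\lesssim\Lambda^3(|h|/\Lambda^2)^{1/16}
\]
for small $h$, so there is no spontaneous magnetization. Throughout, $\lesssim$ and $O(\cdot)$ hide universal constants \cite{Volume}.

For the second result, divide the gas into cubic bins of side $L$ centered at points $z$. Let
\[
M_z=\int F(x-z)\,(\psi^\dagger_\up\psi_\up-\psi^\dagger_\dn\psi_\dn),
\]
where the profile $F$ vanishes outside the bin, $|F|\le1$ and $|\nabla F|\lesssim1/L$. \emph{For $b\Lambda\le c$ and large $V$, any state whose grand potential at $h=0$ exceeds the equilibrium value by at most $\omega\Lambda^5V$, with $\omega\le1$, obeys}
\begin{equation}
\overline{\av{|M_z|}}\lesssim(\Lambda L)^3\left[\omega+(\Lambda L)^{-2}\right]^{1/17}.
\label{domains}
\end{equation}
The bar is the average over bins. By spin rotation symmetry, this holds along any axis.

The lower bound in Eq.~(\ref{main}) holds because the pressure is convex and even in $h$. The upper bound starts from reflection positivity in spin space \cite{Lieb,Kubo,Lee}. Consider
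\[
H_{ij}=H_i\otimes1+1\otimes H_j-g\int X_i(x)\otimes X_j(x),
\]
where $i,j\in\{1,2\}$ and $H_i$, $X_i(x)$ are real symmetric matrices acting on one spin component. The Dyson series writes the partition function as $\int z_iz_j$. The measure on interaction vertices is positive, and the $z_i$ are real single-component traces. The Cauchy--Schwarz inequality gives
\begin{equation}
P_{12}\le\tfrac12(P_{11}+P_{22}).
\label{CS}
\end{equation}
Choosing $X_1=\psi^\dagger\psi$ with chemical potential $\mu$, and $X_2=\psi^\dagger\psi+h/g$ with chemical potential $\mu-h$, one recovers the known bound
\begin{equation}
P(\mu+h,\mu-h)-P(\mu,\mu)\le h^2/2g .
\label{KK}
\end{equation}
The constant $h/g$ is a background density of one component which shifts the chemical potential of the other. It is static, and so acts only through the bare coupling. We replace it by a background of fermions which can scatter.

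Take $h>0$, define the small number $\eta=(h/\Lambda^2)^{15/16}$, and choose $\eta/\Lambda$ as the unit of length. Then $\Lambda=\eta$ and $h=\eta^{46/15}$, and the right side of Eq.~(\ref{main}) is $Ch^2$. If $b>1/2$ in these units, then $g\gtrsim1$ and Eq.~(\ref{KK}) suffices. We may therefore assume $b\le1/2$.

Give each component an auxiliary band of fermion modes $d_{q\sigma}$, $|q|\le2$. Add to $H$ the number of holes $N_h=\sum d_{q\sigma}d^\dagger_{q\sigma}$, so that each hole costs unit energy. Fix a smooth even function $0\le\phi\le1$ which equals 1 for $|q|\le1/4$ and 0 for $|q|\ge1/2$, and put
\[
d_\sigma(x)=V^{-1/2}\sum_q\phi(q)d_{q\sigma}e^{iqx},\qquad
\Psi_\sigma=\psi_\sigma+\lambda_\sigma d_\sigma .
\]
Replace the interaction in Eq.~(\ref{H}) by
\[
H_{\rm int}=-\int\Psi^\dagger_\up\Psi^\dagger_\dn D,\qquad D=g\Psi_\dn\Psi_\up=A+gR,
\]
where $A=g\psi_\dn\psi_\up$ and $R=\lambda_\dn d_\dn\Psi_\up+\lambda_\up\psi_\dn d_\up$. Equation~(\ref{CS}) still applies, since $\Psi^\dagger\Psi$ is real in a basis of standing waves. The chemical potentials couple only to the original atoms, whose densities are $n_\sigma=\partial P/\partial\mu_\sigma$.

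The $T$ matrix $t$ and its average $\tau$ over the band are defined by
\begin{gather*}
\Pi(Q,E)=\frac1V\sum_k\frac1{\epsilon_k+\epsilon_{Q-k}+E},\\
t=\frac1{1/g-\Pi},\qquad \tau=\frac1V\sum_q\phi(q)^2\,t(q,1).
\end{gather*}
Unlike $g$, the number $\tau$ is bounded above and below by positive constants (see the Supplemental Information). Set $\lambda=\sqrt{h/\tau}$, so that $\lambda\lesssim\eta^{23/15}$ and $\lambda\le\eta^{3/2}$. We show below that
\begin{equation}
\frac{\partial P}{\partial\lambda_\dn}=2\tau\lambda_\dn n_\up+O(\eta^{23/5})
\label{response}
\end{equation}
for $0\le\lambda_\sigma\le\lambda$ and $|\mu_\sigma|\le2\eta^2$, and likewise with the spins exchanged. Each band thus shifts the chemical potential of the opposite component.

Equation~(\ref{response}) implies the theorem. Increase the $\lambda_\sigma$ from zero while keeping $\mu_\up+\tau\lambda_\dn^2$ and $\mu_\dn+\tau\lambda_\up^2$ fixed. The leading terms in $dP$ cancel, and $\lambda\eta^{23/5}\lesssim h^2$. Apart from the constant contribution of the uncoupled bands, the pressure of the enlarged system is therefore
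\[
P(\mu_\up+\tau\lambda_\dn^2,\ \mu_\dn+\tau\lambda_\up^2)+O(h^2),
\]
where $P$ now refers to the original gas. In Eq.~(\ref{CS}), let label 1 have chemical potential $\mu$ and band coupling 0, and let label 2 have $\mu-h$ and $\lambda$. Up to $O(h^2)$, we find $P_{12}=P(\mu+h,\mu-h)$ and $P_{11}=P_{22}=P(\mu,\mu)$. This is Eq.~(\ref{main}).

To derive Eq.~(\ref{response}) we need three estimates for the Gibbs state of the enlarged system. Write $\nr{X}=\av{X^\dagger X}^{1/2}$. Fields without an argument are taken at $x=0$, and omitted spin labels are arbitrary. Let $\xi_p$ stand for either $\psi_{p\up}$ or $\lambda_\up d_{p\up}$. Fix a smooth even cutoff $0\le\theta\le1$ which equals 1 for $|p|\le1$ and 0 for $|p|\ge2$. For $u\in\mathbb R^3$ and $|f(k)|\le(1+k^2)^{-1}$, define
\begin{align*}
\xi[u]&=V^{-1/2}\textstyle\sum_p\theta(p)\xi_pe^{ipu},\\
\psi(f;x)&=V^{-1/2}\textstyle\sum_kf(k)\psi_ke^{ikx},\\
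B&=V^{-1}\textstyle\sum_{kk'}\theta(k+k')e^{i(k+k')u}f(k)\psi_{k'\dn}\psi_{k\up},
\end{align*}
and define $d[u]$ like $\xi[u]$. The operators $\xi[u]$, $d[u]$, $d(x)$ and $\psi(f;x)$ have operator norm $O(1)$. Let $n_{>K}$ be the density of atoms with $|k|>K$, let $n_h=\av{N_h}/V$, and put
\[
\Delta=\eta^{13/5}+\eta^{-2/5}\sqrt{n_h}.
\]
The estimates, proved in the Supplemental Information, are
\begin{gather}
\begin{gathered}
\nr{\psi}\lesssim\eta^{3/2},\qquad n_{>K}\lesssim\eta^4/K\quad(K\ge\eta),\\
\nr{D}+\nr{\Psi\xi[u]}\lesssim\eta^2,
\end{gathered}\label{E1}\\
\nr{d^\dagger[u]D}+\eta^{-1/10}\big(\nr{\psi d^\dagger[u]}+\nr{d^\dagger[u]}\big)\lesssim\Delta,\label{E2}\\
\begin{gathered}
|\av{D^\dagger B\Psi d^\dagger[v]}|+\lambda|\av{D^\dagger\xi^\dagger[v]B\Psi}|\\
\lesssim(1+|u|)^2\eta^2\Delta .
\end{gathered}\label{E3}
\end{gather}
Equation~(\ref{E2}) also holds with $d^\dagger(x)$ in place of $d^\dagger[u]$.

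By translation invariance, $\partial P/\partial\lambda_\dn=2\,{\rm Re}\,I$ with $I=\av{\Psi^\dagger_\up d^\dagger_\dn D}$. The part of $\psi^\dagger_\up$ with momentum weight $1-\phi$ contributes $O(\eta^2\Delta)$, by Eqs.~(\ref{E1}) and (\ref{E2}). The rest is the sum of $\av{O_1D}$ over the two choices of $\xi$, where for any function $r(p,q)$
\[
O_r=V^{-1}\sum_{pq}\phi(p)\phi(q)\,r(p,q)\,\xi^\dagger_pd^\dagger_{q\dn}.
\]
We evaluate $\av{O_1D}$ from the exact identity $\av{[Y,H]}=0$, with
\begin{gather*}
Y=V^{-1}\sum_{pqk}y(p,q,k)\,\xi^\dagger_pd^\dagger_{q\dn}\psi_{k'\dn}\psi_{k\up},\\
y=\frac{\phi(p)\phi(q)\,t(p+q,E_p)}{\epsilon_k+\epsilon_{k'}+E_p},\qquad k'=p+q-k .
\end{gather*}
Here $E_p=1-\mu_\dn-\epsilon_p$ for $\xi=\psi_\up$, and $E_p=2-\mu_\up-\mu_\dn$ for $\xi=\lambda_\up d_\up$. All $(p,q)$ derivatives of $y$ are $O((1+k^2)^{-1})$, as checked in the Supplemental Information. Hence
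\begin{equation}
y=\int d^3u\,d^3v\,e^{-i(pu+qv)}f_{uv}(k),
\label{Fourier}
\end{equation}
where $\sup_k(1+k^2)|f_{uv}(k)|$ decays faster than any power of $|u|+|v|$. In the same way, $O_t$ is an absolutely convergent superposition of products $\xi^\dagger[u]d_\dn^\dagger[v]$.

The commutator with the quadratic part of $H$ cancels the denominator of $y$. It contributes $\av{O_t\psi_\dn\psi_\up}=\av{O_t(D/g-R)}$ per volume. For the interaction we use
\[
[\psi_\up,H_{\rm int}]=-\Psi^\dagger_\dn D,\qquad[\psi_\dn,H_{\rm int}]=\Psi^\dagger_\up D.
\]
The commutators of $d_{q\sigma}$ are the corresponding Fourier components times $\lambda_\sigma\phi(q)$. Three kinds of terms arise.

(i) The anticommutator of $\psi_{k'\dn}$ with the $\Psi^\dagger_\dn$ produced by $\psi_{k\up}$ gives $-\av{O_{t\Pi}D}$.

(ii) The other terms from the two annihilation operators are, by Eq.~(\ref{Fourier}) and the symmetry $k\leftrightarrow k'$, superpositions of $\av{\xi^\dagger[u]\Psi^\dagger\psi(f;0)d^\dagger[v]D}$. Each is $\lesssim\nr{\Psi\xi[u]}\nr{d^\dagger[v]D}\lesssim\eta^2\Delta$.

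(iii) The commutators of $\xi^\dagger_p$ and $d^\dagger_{q\dn}$ replace them by Fourier components of $D^\dagger\Psi_\dn$ and $\lambda_\dn D^\dagger\Psi_\up$, times bounded smooth factors. Insert $\theta(k+k')$, which is 1 on the support of $y$, and use Eq.~(\ref{Fourier}). This gives superpositions of the two expressions in Eq.~(\ref{E3}), of total size $O(\eta^2\Delta)$.

Since $t(1/g-\Pi)=1$, the identity becomes
\[
\av{O_1D}=\av{O_tR}+O(\eta^2\Delta).
\]
The leading part of $\av{O_tR}$ comes from $\xi=\psi_\up$ and the term $\lambda_\dn d_\dn\psi_\up$ of $R$. There we write $d^\dagger_{q\dn}d_\dn=V^{-1/2}\phi(q)-d_\dn d^\dagger_{q\dn}$. The first term yields
\begin{multline*}
\frac{\lambda_\dn}{V^2}\sum_{pq}\phi(p)\phi(q)^2\,t(p+q,E_p)\av{\psi^\dagger_{p\up}\psi_{p\up}}\\
=\tau\lambda_\dn n_\up+O(\lambda\eta^4|\ln\eta|),
\end{multline*}
by Eq.~(\ref{E1}) and $t(p+q,E_p)=t(q,1)+O(|p|+\eta^2)$. By the Cauchy--Schwarz inequality, every other term of $\av{O_tR}$ is at most of order $\lambda\eta^{3/2}\nr{\psi d^\dagger}$, $\lambda^2\nr{d^\dagger}$ or $\lambda^3$. All these errors are $O(\eta^2\Delta)$, so
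\begin{equation}
I=\tau\lambda_\dn n_\up+O(\eta^2\Delta).
\label{I}
\end{equation}

It remains to bound $n_h$. A Gibbs state satisfies the energy--entropy inequality \cite{BR}
\[
\av{X^\dagger[H,X]}\ge T\av{X^\dagger X}\ln\frac{\av{X^\dagger X}}{\av{XX^\dagger}} .
\]
Take $X=d^\dagger_{q\dn}$, use $Tx\ln(1/x)\le x/2+Te^{-1/2T}$, and sum over $q$. The density of spin-down holes is then $\lesssim\lambda|\av{d_\dn D^\dagger\Psi_\up}|+\eta^6$. Commuting $d_\dn$ through $D^\dagger$ shows that this expectation is $I^*+O(\lambda\eta^3)$. With Eq.~(\ref{I}) for both spins we get $n_h\lesssim\eta^6+\eta^{31/10}\sqrt{n_h}$. Thus $n_h\lesssim\eta^6$ and $\Delta\lesssim\eta^{13/5}$. This proves Eq.~(\ref{response}) and completes the proof of the theorem.

Could the gas still form domains with zero net moment? To prove Eq.~(\ref{domains}), return to the original gas and set $\Lambda=1$. The Supplemental Information gives $0\le P\lesssim1$. The Gibbs variational principle at chemical potential $\mu+1$ then shows that the given state $\rho$ has density $O(1)$. We may therefore assume that $L$ is large.

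For signs $s_z=\pm1$, define
\[
H_s=H-\frac h2\sum_zs_zM_z,\qquad\cos\vartheta(x)=\frac12\sum_zs_zF(x-z),
\]
with $H$ at zero field. Take the Hamiltonian in a uniform field $h$, rotate its spins about a transverse axis by $\pm\vartheta(x)$, and average over the two signs. The interaction is unchanged, and the field becomes $h\cos\vartheta$. Each hopping term is multiplied by $\cos[(\vartheta(x)-\vartheta(x'))/2]$, which changes the energy by $O(L^{-2})$ per atom. Convexity of the pressure and Eq.~(\ref{main}), at chemical potential $\mu+O(L^{-2})$, give
\begin{equation}
P[H_s]\le P(\mu,\mu)+O(h^{17/16}+L^{-2}).
\label{twist}
\end{equation}

Now measure the signs of the $M_z$ gently, with the operators
\[
U_s=\prod_z\cos\left[\tfrac\pi4(1-s_z\tilde M_z)\right],\qquad\sum_sU_s^2=1,
\]
where $\tilde M_z$ is $M_z$ clipped to $[-1,1]$. The mean of $s_zM_z$ over outcomes is at least $\av{|M_z|}-1$. By the localization formula (\ref{IMS}), the mean energy rises by $O(V/L^2)$. The map $\rho\mapsto\sum_sU_s\rho U_s$ cannot lower the entropy, and conditioning on $s$ lowers it on average by at most $\ln2$ per bin. Applying the variational principle and Eq.~(\ref{twist}) to each outcome gives
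\[
h\sum_z\big(\av{|M_z|}-1\big)\lesssim V(\omega+h^{17/16}+L^{-2}).
\]
Taking $h$ to be a small multiple of $(\omega+L^{-2})^{16/17}$ proves Eq.~(\ref{domains}).

Reference~\cite{Sanner} offered three explanations for the lack of order in the atom--pair mixture: strong repulsion does not produce ferromagnetism, the sample was too warm, or the pairs invalidate the model of repulsive atoms. For the equilibrium zero-range gas, Eq.~(\ref{main}) eliminates the second. Whatever happens when the pairs are projected out \cite{Pilati,Chang}, no ferromagnetic phase survives when they are kept. Equation~(\ref{domains}) allows the microdomains of Refs.~\cite{Amico,Scazza}, but shows that macroscopic domains cannot persist as the gas equilibrates.

Our results do not constrain the first moments after a quench to the upper branch, when $\omega$ is of order one. We have not evaluated the constants, so we make no numerical comparison with the measured fluctuations. We also do not expect the exponent $17/16$ to be optimal. A finite susceptibility would correspond to the exponent 2, which we have not proved.

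In conclusion, a Fermi gas with zero-range interactions has neither a spontaneous magnetization nor large magnetic domains in equilibrium. The absence of order observed in Ref.~\cite{Sanner} extends to the entire phase diagram.

\begin{center}\textbf{Supplemental Information}\end{center}

We use the units in which $\Lambda=\eta\ll1$ and $b\le1/2$. We write $\psi^\dagger\psi$ for the total atom density, $N=\int\psi^\dagger\psi$, and $\mathcal C=\int A^\dagger A$, which is proportional to Tan's contact \cite{Werner}.

\emph{The $T$ matrix.} We have $4k^2/\pi^2\le\epsilon_k\le k^2$. In infinite volume and for $\sqrt E\le\pi/b$, the region $|k|\le\sqrt E$ alone contributes at least $\sqrt E/12\pi^2$ to $\Pi(0,0)-\Pi(0,E)$. Also $\Pi(Q,E)\le\Pi(0,E)$, because $1/(x+y)\le1/4x+1/4y$. With $E_0=100\eta^2$ and $|1/a|\le\eta$, it follows that
\begin{equation}
1/g-\Pi(Q,E)\gtrsim\sqrt E,\qquad E_0\le E\le\pi^2/b^2 .
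\label{gap}
\end{equation}

The arguments of $t$ in the main text satisfy $|Q|\le1$ and $1/2\le E\le3$. In this range $1/g-\Pi(0,E)\lesssim1$. After the shift $k\to k+Q/2$, the denominator of $\Pi$ is
\[
E+4b^{-2}\sum_i[1-\cos(bQ_i/2)\cos bk_i],
\]
whose derivatives in $Q$ and $E$ are bounded. Each derivative of $\Pi$ is therefore $\lesssim\int d^3k\,(1+k^2)^{-2}$. Thus $t$ and $\tau$ are of order one, and $t$ has bounded derivatives. The claimed bounds on $y$ follow, since $|\nabla\epsilon|\le2\sqrt\epsilon$ and the higher derivatives of $\epsilon$ are bounded.

\emph{From two atoms to many.} Consider a Hubbard model with the same real symmetric one-body matrix $\mathsf k$ for both spins and with on-site attractions $u_x\ge0$. If it is nonnegative for one atom of each spin, then it is nonnegative on all of Fock space. The following proof extends Goto's \cite{Goto} to inhomogeneous models.

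Adding an arbitrarily small constant to $\mathsf k$, we may assume that the two-body operator $H^{(2)}$ is strictly positive. Regard Fock vectors as matrices $W$ on the one-component Fock space \cite{Lieb}, with site operators $c_x$ and $n_x=c^\dagger_xc_x$. Then
\[
HW=\hat{\mathsf k}W+W\hat{\mathsf k}-\sum_xu_xn_xWn_x,
\]
where $\hat{\mathsf k}$ is the second quantization of $\mathsf k$. By its Dyson series, $e^{-sH}$ preserves positive semidefinite matrices. The two-body wave function $G=\int_0^\infty e^{-sH^{(2)}}\mathbf 1\,ds$ is thus a positive definite matrix, and $H^{(2)}G=\mathbf 1$.

Let $\Gamma=\bigoplus_n\wedge^nG$. We have
\[
c_x\Gamma c_x^\dagger=\Gamma^{1/2}c(v)c^\dagger(v)\Gamma^{1/2}\le G_{xx}\Gamma,
\]
where $v$ is column $x$ of $G^{1/2}$. Together with
\[
\hat{\mathsf k}\Gamma+\Gamma\hat{\mathsf k}=\sum_{xy}(\mathsf kG+G\mathsf k)_{xy}\,c^\dagger_x\Gamma c_y,
\]
this gives the matrix inequality $H\Gamma\ge\sum_xc^\dagger_x\Gamma c_x\ge0$. Hence $0\le e^{-sH}\Gamma\le\Gamma$. Every Hermitian $W$ lies between multiples of $\pm\Gamma$, so $e^{-sH}$ stays bounded as $s\to\infty$. Therefore $H\ge0$.

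\emph{Operator inequalities.} Let $H_*$ be Eq.~(\ref{H}) with $\mu_\sigma=-E_0/2$, and let
\[
e_K(x)=A^\dagger A+K\psi^\dagger\psi+K^4 .
\]
We claim that $H_*\ge0$ and that, for $K\ge\eta$,
\begin{align}
K^2N_{>K}&\lesssim H_*+K\mathcal C,\label{tail}\\
K\int w\,e_K&\lesssim H_*+K^5\int w .\label{local}
\end{align}
Here $N_{>K}$ counts atoms with $|k|>K$. In Eq.~(\ref{local}) we may take $w=1$. If $K$ exceeds a constant, we may also take any $0<w\le1$ with $|\ln w(x)-\ln w(y)|\le4|x-y|$.

At fixed total momentum, a two-body contact interaction has rank one. The two-body operator with dispersion $\tilde\epsilon_k>0$ and coupling $\tilde g$ is therefore nonnegative if $V^{-1}\sum_k1/2\tilde\epsilon_k\le1/\tilde g$. Equation~(\ref{gap}) then gives $H_*\ge0$.

For Eq.~(\ref{tail}), lower $\epsilon_k+E_0/2$ by $K^2/5$ on $|k|>K$. This raises the sum by at most $c_1K$, so we may take $1/\tilde g=1/g+c_1K$. Since $\tilde g\ge g-c_1Kg^2$, Eq.~(\ref{tail}) follows.

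Equation~(\ref{local}) is trivial for $K\ge1/b$, where $e_K\lesssim K^4$. For smaller $K$ we work with two atoms. Equation~(\ref{gap}) at $E=E_0+K^2$ allows $1/\tilde g=1/g-c_2K$, so that $\tilde g\ge g+c_2Kg^2$. Hence $K\mathcal C+K^2\lesssim H_*+K^2$. Let $\Theta$ project the first atom onto $|k|\le c_3K$. Bound $K^2(1-\Theta)$ by Eq.~(\ref{tail}) at the scale $c_3K$. For large $c_3$ the resulting contact term can be absorbed on the left, leaving
\[
K\mathcal C+K^2\lesssim H_*+K^2\Theta .
\]

We localize this inequality with the lattice form of the IMS formula \cite{CFKS}. Let $U_s(\mathbf x)$ be real functions of the atomic configuration with $\sum_sU_s^2=1$. They commute with everything in Eq.~(\ref{H}) except the hopping. Bounding a Hermitian matrix by its absolute row sums gives
\begin{equation}
\sum_sU_sHU_s-H\le\frac1{2b^2}\sum_{s,\mathbf x'}[U_s(\mathbf x)-U_s(\mathbf x')]^2,
\label{IMS}
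\end{equation}
where $\mathbf x'$ differs from $\mathbf x$ by one hop. Use the two functions $\zeta=\sqrt{w(x_1)/2}$ and $\sqrt{1-\zeta^2}$, and drop the second localized term by $H_*\ge0$. The error vanishes for constant $w$. Otherwise it is $O(w(x_1))$, and is absorbed when $K$ is large. We obtain
\[
w(x_1)(K\mathcal C+K^2)\lesssim H_*+K^2\zeta\Theta\zeta .
\]
Add the same inequality for the second atom and pass to Fock space. By the Pauli principle, the second quantization of $\zeta\Theta\zeta$ is at most $2\,{\rm Tr}\,\zeta\Theta\zeta\lesssim K^3\int w$. This proves Eq.~(\ref{local}).

\emph{Proof of Eq.~(\ref{E1}).} From here on, $H$ includes the bands. They change the interaction by $-\int(A^\dagger R+R^\dagger A+gR^\dagger R)$. Using $A^\dagger R+R^\dagger A\le\eta A^\dagger A+R^\dagger R/\eta$ and $R^\dagger R\lesssim\eta^3(\psi^\dagger\psi+\eta^3)$, we find
\[
H\ge H_*+N_h-O(\eta\mathcal C+\eta^2N+\eta^5V).
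\]
Equation~(\ref{local}) with $w=1$ and $K=\kappa\eta$, $\kappa\ge1$, gives
\[
\eta\mathcal C+\eta^2N\lesssim H_*/\kappa+\kappa^4\eta^5V .
\]
Summing Eq.~(\ref{tail}) over $K=2^j\eta$ gives
\[
H_f:=\eta^{3/2}\sum_{k\sigma}|k|^{1/2}\psi^\dagger_{k\sigma}\psi_{k\sigma}\lesssim H_*+\eta^5V .
\]
With $\kappa$ a large constant, these combine to
\[
H-H_*/2\ge c_4H_f+N_h-O(\eta^5V).
\]
The right side is an ideal gas with pressure $O(\eta^5)$ for $T\le\eta^2$. The trial state with no atoms and full bands shows that $P[H]\ge0$. Hence $0\le P[H]\lesssim\eta^5$, and by Jensen's inequality
\[
\av{H_*}/2V\le P[H-H_*/2]-P[H]\lesssim\eta^5 .
\]
The bounds on $\nr\psi$, $n_{>K}$ and $\nr D$ follow. Without bands and at a fixed small $\eta$, the same argument gives $0\le P\lesssim\Lambda^5$.

For $\Psi\xi[u]$, the terms containing $\lambda d$ are $O(\eta^3)$. In the remaining term, split both fields into momentum shells of outer radius $K=2^j\eta$. A shell field has operator norm $\lesssim K^{3/2}$ and state norm $\lesssim\eta^2K^{-1/2}$. Two shells $K\le K'$ therefore contribute at most of order $\eta^2K^{3/2}K'^{-1/2}$. The smaller radius is $O(1)$, so the sum is $O(\eta^2)$.

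\emph{Proof of Eq.~(\ref{E2}).} Complete each band to a full lattice species by adjoining filled modes. Holes then have positions $y_i$, which commute with $H_*$ and $e_K$. Let $\chi(x)=(1+|x|)^{-4}$, and let $1_z$ indicate a hole in the unit cube at $z$. For each hole configuration, $1_{z+x}\lesssim w(x)=\max_i\chi(z+x-y_i)$ and $\int w\lesssim N_h$. Equation~(\ref{local}) with $K=\eta^{-1/5}$ and translation invariance give
\[
\av{e_K(0)1_z}\lesssim\eta^5/K+K^4n_h\lesssim\Delta^2
\]
for every $z$.

Split the mode function of $d[u]$ into its pieces $\varphi_z$ in unit cubes. The cutoff is smooth, so $\sum_z\|\varphi_z\|\lesssim1$. Moreover $d(\varphi_z)d^\dagger(\varphi_z)\le\|\varphi_z\|^21_z$. The triangle inequality now bounds $\nr{Ad^\dagger[u]}$, $K^{1/2}\nr{\psi d^\dagger[u]}$ and $K^2\nr{d^\dagger[u]}$ by $O(\Delta)$. Finally, $\nr{gR}\lesssim\eta^3\le\Delta$. The argument for $d(x)$ is the same.

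\emph{Crowded regions.} Let $N_z=\int\chi(x-z)\psi^\dagger\psi$ count the atoms near $z$. There is a constant $\gamma$ such that
\begin{equation}
\av{e_K(0)\,1(N_0\ge\gamma K^3)}\lesssim\eta^5/K,\qquad K\ge\eta^{-1/10}.
\label{crowd}
\end{equation}
To see this, let $z$ run over a maximal set of lattice sites at mutual distance at least 1. For a large constant $\gamma'$, put
\[
j_z=2^{-1/2}\min\{1,e^{(N_z-\gamma'K^3)/2}\}.
\]
For each subset $s$ of these sites, define
\[
U_s=\prod_{z\in s}j_z\prod_{z\notin s}(1-j_z^2)^{1/2}.
\]
A hop at $x$ changes each factor by $O(b\,j_z\chi(x-z))$. Since $1-\prod_z\alpha_z\le\sum_z(1-\alpha_z)$ for $0\le\alpha_z\le1$, the error in Eq.~(\ref{IMS}) is $\lesssim\sum_zj_z^2N_z$. Apply Eq.~(\ref{local}) between factors $U_s$, with $w$ a fixed small multiple of $\sum_{z\in s}\chi(x-z)$, and sum over $s$. With $\bar e_z=\int\chi(x-z)e_K\ge KN_z$, the result is
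\[
K\sum_zj_z^2\,\bar e_z\lesssim H_*+\sum_zj_z^2(N_z+K^5).
\]
The term $N_z$ is absorbed on the left because $K$ is large. So is $K^5$ where $N_z\ge\gamma'K^3/2$, because $\gamma'$ is large. Elsewhere $j_z^2K^5\le K^5e^{-K^3}\lesssim\eta^5$. Translation invariance gives $K\av{\bar e_0\,1(N_0\ge\gamma'K^3)}\lesssim\eta^5$. Since $N_x\le16N_0$ for $|x|\le1$, Eq.~(\ref{crowd}) follows with $\gamma=16\gamma'$.

\emph{Proof of Eq.~(\ref{E3}).} We first show that $B$ has norm $\lesssim(1+|u|)^2K$ on vectors with $N_0\lesssim K^3$, where $K\ge1$. Write $B=\int\check\theta(x-u)\psi_\dn(x)\psi_\up(f;x)$, where $\check\theta$ is the rapidly decaying Fourier transform of $\theta$.

For the part of $f$ with $|k|>K$, the operator $\psi(f;x)$ has norm $\lesssim K^{-1/2}$. The Cauchy--Schwarz inequality in $x$ bounds this part of $B$ by
\[
K^{-1/2}\Big(\int\frac{|\check\theta(x-u)|^2}{\chi(x)}\Big)^{1/2}K^{3/2}\lesssim(1+|u|)^2K .
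\]
Split the rest of $f$ into dyadic shells of outer radius $1\le J\lesssim K$. In each shell the spin-down momentum is at most $J+2$, so the shell contributes $O(J^{3/2}J^{-1/2})$. The sum is $O(K)$.

Now let $K_j=2^j\eta^{-1/10}$. At the far right of either expression in Eq.~(\ref{E3}), insert the projections onto $N_0<\gamma K_1^3$ and onto $\gamma K_j^3\le N_0<\gamma K_{j+1}^3$ for $j\ge1$. We suppress the common factor $(1+|u|)^2$.

In the lowest sector, Eqs.~(\ref{E1}) and (\ref{E2}) bound the first expression by $O(\eta^2K_1\eta^{1/10}\Delta)$ and the second by $O(\lambda\eta^2K_1\eta^{3/2})$. Both are $O(\eta^2\Delta)$.

In sector $j$, the product $B\Psi$ removes at most three atoms. Thus $D^\dagger$ acts on a vector with $N_0\ge\gamma K_{j-1}^3$. The operator $D$ cannot increase $N_0$, and $D^\dagger D\lesssim e_{K_{j-1}}$. By Eq.~(\ref{crowd}), the left factor in the Cauchy--Schwarz inequality is $\lesssim(\eta^5/K_j)^{1/2}$. The same equation, with $\psi^\dagger\psi+1\le e_{K_j}/K_j$, bounds the right factor by $O(K_j(\eta^5/K_j^2)^{1/2})$. The sector therefore contributes $O(\eta^5K_j^{-1/2})$. The sum over $j$ is $O(\eta^5)$, and $\eta^5\le\eta^2\Delta$. This proves Eq.~(\ref{E3}).

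\begin{thebibliography}{99}
\bibitem{Volume} Large $V$ is used to approximate explicit momentum sums and their derivatives by integrals, and to accommodate the bins. The required size may depend on $b$, $a$, $\Lambda$, $h$ and $L$. It does not depend on $T$, $\mu_\sigma$ or $\lambda_\sigma$ within the stated ranges. The case $T=0$ therefore follows by taking $T\to0$.
\end{thebibliography}

\end{document}
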